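\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Per}{\mathrm{Per}_\tau}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\oo}{\mathsf{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}[section]

\title[Metastable lifetime of the Ising model]{Small field asymptotics of the metastable lifetime of the Ising model in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
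\keywords{metastability; Glauber dynamics; Wulff shape; submodular functions}

\begin{document}
\begin{abstract}
Under Glauber dynamics with a small field $h>0$, the minus phase of a ferromagnet on $\Z^d$ survives for a long time before it turns into the plus phase. For the nearest neighbor Ising model in any dimension $d\ge3$ and at any subcritical temperature, we prove that this time is $\exp((\lambda_c+o(1))h^{1-d})$, where $(d+1)\lambda_c$ is the free energy of the critical Wulff droplet. The planar case is a 1998 theorem of Schonmann and Shlosman. Our proof covers every finite range ferromagnet satisfying a phase separation condition. It rests on a free energy of sets which extends to a convex functional of functions, and which can therefore be computed by Taylor expansion and mollification.
\end{abstract}
\maketitle

\section{Introduction and main result}
\subsection{Main result}
Let $d\ge2$ and let $J:\Z^d\to[0,\infty)$ be even and finitely supported, with $J(0)=0$. The inverse temperature is absorbed in $J$ and in the field. The Ising measure in a finite set $D\subset\Z^d$, with field $a:D\to\R$ and boundary condition $\eta\in\{-1,0,1\}^{\Z^d}$, is
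\[
\mu^\eta_{D,a}(\sigma)=\frac1{Z^\eta_D(a)}\exp\Big(\sum_{\{x,y\}\cap D\ne\emptyset}J(x-y)\sigma_x\sigma_y+\sum_{x\in D}a_x\sigma_x\Big),
\]
where $\sigma\in\{-1,1\}^D$ is extended by $\eta$ outside $D$. The constant boundary conditions are denoted by $+$, $-$ and $0$. Let $\mu^\pm$ be the plus and minus phases at zero field, and let $m=\mu^+(\sigma_0)$. In the \emph{Glauber dynamics} with field $h$, each spin of $\Z^d$ is resampled at rate one from its conditional law in the constant field $h$. We write $\nu P^h_t$ for the law at time $t$ when the initial law is $\nu$.

For $A\subset\Z^d$ put $s_A=\one_A-\one_{A^c}$, and let $Q_n=\{1,\dots,n\}^d$. The \emph{surface tension} and the \emph{Wulff shape} are
\begin{equation}\label{eq:tau}
\tau(\xi)=\lim_{n\to\infty}\frac1{n^d}\int_\R\log\frac{Z^+_{Q_n}(0)}{Z^{s_{\{x:\,\xi\cdot x>t\}}}_{Q_n}(0)}\,dt,\qquad
W=\{x\in\R^d: x\cdot\xi\le\tau(\xi)\ \ \forall\xi\}.
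\end{equation}
This is the usual free energy per unit area of a Dobrushin interface \cite{MMR}, averaged over the position of the plane. Lemma~\ref{lem:cell} shows that the limit exists and is a seminorm.

Let $\partial A$ be the set of pairs $\{x,y\}$ with $x\in A$, $y\notin A$ and $|x-y|_\infty\le\ell$, where $\ell\ge1$ bounds the range of $J$. Cutting each side of $Q_n$ into $k$ nearly equal intervals gives $k^d$ \emph{blocks} $B$, and we set $\|u\|_k=\sum_B|\sum_{x\in B}u_x|$. We work under the following phase separation condition.

\begin{assumption}\label{assump}
We have $m>0$, and $\tau$ is a norm. For every $K>0$ there is $P>0$ such that the following holds for every $\eps>0$, all large $k$, and then all large $n$. With $\mu^-_{Q_n,0}$-probability at least $1-e^{-Kn^{d-1}}$, there is a union of blocks $A$ with $|\partial A|\le Pn^{d-1}$ and $\|\sigma-ms_A\|_k\le\eps n^d$.
\end{assumption}

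\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{assump} holds, and let
\[
\lambda_c=\frac{|W|}{d+1}\Big(\frac{d-1}{2m}\Big)^{d-1}.
\]
Let $t=\exp(\lambda h^{1-d})$ with $\lambda>0$. Then, as $h\downarrow0$:
\begin{enumerate}
\item[(i)] if $\lambda<\lambda_c$ and $\nu$ is stochastically dominated by $\mu^-$, then $\nu P^h_t\to\mu^-$ weakly;
\item[(ii)] if $\lambda>\lambda_c$, then $\nu P^h_t\to\mu^+$ weakly for every $\nu$.
\end{enumerate}
\end{theorem}

For the classical model the assumption follows from known equilibrium results, so the theorem is unconditional there.

\begin{proposition}\label{prop:nn}
Assumption~\ref{assump} holds for the nearest neighbor model $J(x)=\beta\one\{|x|_1=1\}$ for all $d\ge3$ and $\beta>\beta_c$.
\end{proposition}

\begin{remark}
Put $\alpha=(d-1)/d$ and $w=d|W|^{1/d}$. A Wulff shaped droplet of volume $vh^{-d}$ has free energy $\Phi(v)h^{1-d}$, where
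\[
\Phi(v)=wv^\alpha-2mv .
\]
The concave function $\Phi$ is maximal at $v_c=(\alpha w/2m)^d$, and its maximum is $\Gamma=wv_c^\alpha/d=(d+1)\lambda_c$. The factor $d+1$ appears because a droplet born anywhere in a space-time cone of volume about $t^{d+1}$ can reach the origin by time $t$.
\end{remark}

\subsection{Previous works}
A lifetime exponential in $h^{1-d}$ was conjectured by Aizenman and Lebowitz \cite{AL}. Schonmann \cite{Sch} proved this order in every dimension at low temperature, with different constants in the upper and lower bounds. Schonmann and Shlosman \cite{SS} obtained the sharp constant for $d=2$ at all subcritical temperatures; see \cite{GMV} for a finite volume refinement. Their proof uses planar contours and skeletons. It also gives an expansion of the metastable state in powers of $h$, which we do not address.

For $d\ge3$, the equilibrium Wulff construction is due to Bodineau \cite{B99} and to Cerf and Pisztora \cite{CP}. Bodineau, Graham and Wouts \cite{BGW} used this theory to carry the nucleation and growth argument of \cite{SS} to all dimensions, in the setting of the dilute model and under percolation and mixing hypotheses. They obtained upper bounds on the lifetime of the kind stated in (ii). Cerf and Manzo \cite{CM} found the sharp exponent in all dimensions in a different regime, where the field is fixed and the temperature tends to zero. To the best of our knowledge, the sharp lower bound (i), and with it the existence of a threshold $\lambda_c$, has not been proved at any fixed temperature in any dimension $d\ge3$.

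\subsection{Our contribution}
We prove both halves of Theorem~\ref{thm:main} by studying one quantity, the free energy $F(A)$ needed to hold the plus phase on $A$ and the minus phase elsewhere with a weak field.

The method for computing $F$ is taken from Sarkar's work \cite{Sar} on the spectral heat content. There, a functional of sets is extended to functions by integrating over level sets. The extension is evaluated on smooth functions by Taylor expansion. It decreases under mollification, which gives a sharp lower bound for rough sets with no analysis of their boundary. In \cite{Sar} the last property comes from the concavity of an infimum along a path. Here it comes from the FKG inequality, which makes $F$ submodular, so that its extension is convex \cite{Lov}. Submodular energies of finite range were treated from a related viewpoint in \cite{CGL}.

The result is a lower bound on $F$ for all shapes and a matching upper bound for Wulff shapes. For the nearest neighbor model these two bounds could also be extracted from \cite{B99,CP}. The direct proof works for every $J$ and uses no random cluster representation. Submodularity enters a second time in the dynamics, where it shows that a nearly critical domain contains no deep trap.

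To prove (i), we kill the dynamics when some large window contains a critical volume of plus phase. The killed law has a decreasing density, a property familiar from \cite{PW}, and this reduces an estimate in an exponentially large region to a local one. To prove (ii), we follow the scheme of growing Wulff domains from \cite{SS}. We replace its spatial mixing estimates by a truncation argument of the type used for elliptic equations with $L^1$ data \cite{BG}.

Section~\ref{sec:ex} treats the nearest neighbor model and Section~\ref{sec:pre} collects preliminaries. The functional is evaluated on smooth functions in Section~\ref{sec:fun} and on sets in Section~\ref{sec:sets}. Parts (i) and (ii) are proved in Sections~\ref{sec:low} and~\ref{sec:up}.

\section{Example: the nearest neighbor model}\label{sec:ex}
We use the following exponential tightness theorem \cite{B99,BIV,CP}. It rests on Pisztora's coarse graining \cite{Pis}, whose hypotheses hold for all $\beta>\beta_c$ by \cite{B05,B06}. Let $u_n$ be the magnetization under $\mu^-_{Q_n,0}$, averaged over mesoscopic boxes and rescaled to the unit cube. For every $K$ there is $P_0$ such that, for all $\delta>0$ and large $n$, with probability at least $1-e^{-Kn^{d-1}}$ one has $\|u_n-ms_E\|_{L^1}\le\delta$ for some set $E\subset[0,1]^d$ of perimeter at most $P_0$.

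\begin{proof}[Proof of Proposition~\ref{prop:nn}]
Given $E$, let $A$ be the union of the blocks of which $nE$ occupies more than half. Apply the relative isoperimetric inequality in single blocks and in pairs of adjacent blocks. This gives $\|\sigma-ms_A\|_k\le(\delta+CP_0/k+o(1))n^d$ and $|\partial A|\le CP_0n^{d-1}$, as required.

Lebowitz and Pfister \cite{LP} proved that the surface tension in the direction $e_1$ is positive when $m>0$. They define it in infinite cylinders, and by Lemma~\ref{lem:F}(c) below it is a lower bound for $\tau(e_1)$. Convexity and lattice symmetry then give $\tau(\xi)\ge\tau(e_1)|\xi|_\infty>0$ for $\xi\neq0$.
\end{proof}

\section{Preliminaries: pressure, screening and perimeter}\label{sec:pre}
\begin{notation}
We put $L=1/h$ and $Q=[-RL,RL]^d\cap\Z^d$, where $R$ is a constant. A set $U\subset Q$ is \emph{regular} if $|\partial U|\le PL^{d-1}$ for a constant $P$, which may grow when we take unions and intersections. The symbol $\oo$ stands for a quantity that is $o(L^{d-1})$, uniformly over the sets, configurations and boundary conditions involved. We write
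\[
M_U=\sum_{x\in U}\sigma_x,\qquad N_U=M_U+m|U|,\qquad |\nabla f|^2(\sigma)=\sum_x\big(f(\sigma^x)-f(\sigma)\big)^2,
\]
where $\sigma^x$ is $\sigma$ flipped at $x$. Thus $N_U/2m$ measures the volume of plus phase in $U$.
\end{notation}

We use freely the FKG inequality, the stochastic monotonicity of $\mu^\eta_{D,a}$ in $a$ and $\eta$, and the monotone coupling and finite speed of propagation of the dynamics; see \cite{FV,Mar}. Ginibre's inequality \cite{Gin} states that $\mu^0_{D,a}(\prod_{x\in S}\sigma_x)\le\mu^0_{D,|a|}(\prod_{x\in S}\sigma_x)$, for arbitrary nonnegative couplings. The pressure $p(t)$ in the constant field $t$ is even and convex. Its right derivative $m(t)$ is the magnetization of the maximal Gibbs state, and $m(t)\downarrow m$ as $t\downarrow0$.

\begin{lemma}
For all finite $U$, all $\eta$, $t\in\R$ and $g>0$,
\begin{gather}
\big|\log Z^\eta_U(t)-|U|p(t)\big|\le C|\partial U|,\label{eq:p}\\
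\mu^+_{U,g}(M_U)-\mu^-_{U,g}(M_U)\le|U|(m(2g)-m)+C|\partial U|/g.\label{eq:infl}
\end{gather}
\end{lemma}
\begin{proof}
Since $\mu^+_{U,t}(M_U)\ge|U|m(t)$, the function $\log Z^+_U(t)-|U|p(t)$ is nondecreasing. Its limits at $\pm\infty$ are $O(|\partial U|)$, and changing $\eta$ costs $O(|\partial U|)$. This proves \eqref{eq:p}. By convexity, $g\mu^+_{U,g}(M_U)\le\log(Z^+_U(2g)/Z^+_U(g))$ and $g\mu^-_{U,g}(M_U)\ge\log(Z^-_U(g)/Z^-_U(0))$. Now \eqref{eq:infl} follows from \eqref{eq:p}.
\end{proof}

In the next two lemmas, $g=g(L)\to0$ and $gL\to\infty$, the sets $A$ and $D$ are regular, and $\mu=\mu^\eta_{D,gs_A}$.

\begin{lemma}\label{lem:screen}
Let $D=X\sqcup U\sqcup Y$ with $U$ regular. Suppose that $U$ contains $cL$ disjoint sets, each of which separates $X$ from $Y$ in the interaction graph of $D$. Then $\mu(\sigma_X,\sigma_Y)=e^{\oo}\mu(\sigma_X)\mu(\sigma_Y)$.
\end{lemma}
\begin{proof}
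Let $e_x$ be the oscillation of $\mu(\sigma_x\mid\sigma_X,\sigma_Y)$ over all conditionings. Monotonicity and \eqref{eq:infl}, applied to $U\cap A$ and $U\setminus A$, give $\sum_{x\in U}e_x=o(L^d)$. By Cauchy--Schwarz, one of the separating sets $S$ satisfies $\sum_{x\in S}\sqrt{e_x}=\oo$.

We can factor $\mu(\sigma_X,\sigma_S,\sigma_Y)=\exp(H_1(\sigma_X,\sigma_S)+H_2(\sigma_S,\sigma_Y))$, where one flip in $S$ changes $H_1$ and $H_2$ by at most $C$. If $q$ is the conditional law of $\sigma_S$ given $(\sigma_X,\sigma_Y)$ and $\mathrm{Ent}$ is Shannon entropy, then
\[
\log\mu(\sigma_X,\sigma_Y)=q(H_1(\sigma_X,\cdot))+q(H_2(\cdot,\sigma_Y))+\mathrm{Ent}(q).
\]
Replace $q$ by the conditional law given all plus spins on $X\cup Y$. In the monotone coupling the two laws disagree at $x$ with probability at most $e_x$. Hence the first two terms change by at most $C\sum_Se_x$. The entropy changes by at most the entropy of the disagreement set, which is at most $2\sum_S\sqrt{e_x}$. So $\log\mu(\sigma_X,\sigma_Y)$ is, up to $\oo$, a function of $\sigma_X$ plus a function of $\sigma_Y$.
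\end{proof}

\begin{lemma}\label{lem:gap}
For every $f$, we have $\Var_\mu f\le e^{\oo}\mu(|\nabla f|^2)$.
\end{lemma}
\begin{proof}
We use the two block recursion; see \cite{Mar}. Fix $\delta>0$ and let $n=\lfloor\delta L\rfloor$. Let $\gamma_j$ be the largest Poincar\'e constant over all slabs $D\cap\{i\le x_1<i+jn\}$ and all boundary conditions. The canonical path bound \cite{Mar} gives $\gamma_2\le L^Ce^{C\delta L^{d-1}}$, since such a slab can be ordered with cut width $C\delta L^{d-1}$.

In a slab of width $(j+1)n$ with $j\ge2$, let $X$ and $Y$ be the first and last $n$ layers. By Lemma~\ref{lem:screen}, the joint law of $(\sigma_X,\sigma_Y)$ is at least $\theta=e^{-\oo}$ times the product of its marginals. Their maximal correlation is thus at most $1-\theta$, and
\[
\theta\,\Var f\le\E\,\Var(f\mid\sigma_X)+\E\,\Var(f\mid\sigma_Y).
\]
Hence $\gamma_{j+1}\le2e^{\oo}\gamma_j$. After $O(1/\delta)$ steps the slab covers $D$. Let $\delta\downarrow0$.
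\end{proof}

For $E\subset\R^d$, let $\Per(E)$ be the total variation of $\one_E$ measured with $\tau$. We recall three facts from \cite{Mag}. First, the variation is lower semicontinuous in $L^1$, and uniformly bounded sets of bounded perimeter form a precompact family. Second, $\Per(E)\ge w|E|^\alpha$, with equality for $E=rW$. Third, if $E$ has finite perimeter and $E_r=E\cap rW$, then for almost every $r$,
\begin{equation}\label{eq:slice}
\Per(rW\setminus E)-\Per(rW)=\Per(E_r)-2\frac{d}{dr}|E_r|.
\end{equation}
Indeed, the gauge of $W$ has gradient of $\tau$-norm one, so by the coarea formula $\frac d{dr}|E_r|$ is the $\tau$-area of $E\cap\partial(rW)$. We write $A_L\to E$ if $L^{-1}(A_L+[0,1)^d)\to E$ in $L^1$.

\section{The interface functional}\label{sec:fun}
For $g\ge0$, a finite set $B$ and any $A\subset\Z^d$, define
\[
F^0(A;B)=\log\frac{Z^0_B(g)}{Z^0_B(gs_A)},\qquad F^+(A;B)=\log\frac{Z^+_B(g)}{Z^{s_A}_B(gs_A)}.
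\]
For $\#\in\{0,+\}$ and $f:\Z^d\to\R$, the functional version is
\[
\widehat F^\#(f;B)=\int_\R F^\#(\{f>t\};B)\,dt .
\]
Let $\partial_BA$ consist of the pairs in $\partial A$ that meet $B$. The substitution $\sigma\mapsto s_A\sigma$ shows that
\begin{equation}\label{eq:gauge}
e^{-F^\#(A;B)}=\mu^\#_{B,g}\Big(\exp\Big(-2\sum_{\{x,y\}\in\partial_BA}J(x-y)\sigma_x\sigma_y\Big)\Big).
\end{equation}

\begin{lemma}\label{lem:F}
\begin{enumerate}
\item[(a)] $F^\#(\cdot;B)$ is submodular and $0\le F^\#(A;B)\le C|\partial_BA|$. The functional $\widehat F^\#(\cdot;B)$ is a seminorm, bounded by $C\sum|f(x)-f(y)|$, where the sum is over pairs within distance $\ell$ that meet $B$.
\item[(b)] $F^0\le F^+$, and both are nondecreasing in $g$. For disjoint $B_i\subset B$ we have $F^0(A;B)\ge\sum_iF^0(A;B_i)$.
\item[(c)] If the sets $B_i\subset B$ are at mutual distance greater than $\ell$, then
\[
F^+(A;B)\le\sum_iF^+(A;B_i)+C\Big|\partial_BA\setminus\bigcup_i\partial_{B_i}A\Big|.
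\]
In particular $F^+(A;B)\le F^+(A;D)$ whenever $A\subset D\subset B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The second derivatives of $\log Z$ in the field are covariances, which are nonnegative by FKG. Adding a site to $A$ raises the effective field by a nonnegative vector that does not depend on $A$. Hence $F^\#$ is submodular, and $\widehat F^\#$ is sublinear by Lov\'asz's theorem \cite{Lov}. It is even, because $F^\#(A;B)=F^\#(A^c;B)$. The upper bounds follow from \eqref{eq:gauge}.

For a field $a\ge0$, Ginibre's inequality shows that $\log(Z^0(a)/Z^0(as_A))$ is nonnegative, and nondecreasing in every coupling and in every $a_x$. A frozen spin corresponds to $a_x=\infty$. Removing couplings gives (b), and freezing $B\setminus\bigcup_iB_i$ gives (c).
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $g\to0$ and $gL\to\infty$. Let $\varphi_L\to\varphi$ in $C^2(\R^d)$, with supports in a fixed compact set. Let $D_L$ be finite sets containing the lattice points of $L\mathcal U$, where $\mathcal U$ is a neighborhood of that compact set. Then for $\#\in\{0,+\}$,
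\[
\lim_{L\to\infty}L^{1-d}\widehat F^\#(\varphi_L(\cdot/L);D_L)=\int_{\R^d}\tau(\nabla\varphi)\,dx .
\]
\end{theorem}

We first treat linear functions. Put $\tau^\#_{g,n}(\xi)=n^{-d}\widehat F^\#(x\mapsto\xi\cdot x;Q_n)$. This is a seminorm bounded by $C|\xi|$, and it does not change when the cube is translated.

\begin{lemma}\label{lem:cell}
The limit \eqref{eq:tau} exists. Both $\tau^0_{g,n}$ and $\tau^+_{g,n}$ converge to $\tau$, locally uniformly, as $g\to0$ and $gn\to\infty$.
\end{lemma}
\begin{proof}
Let $|\xi|=1$. Pack a very large cube in two ways: with cubes of side $n$, and with cubes of side $n'$ separated by corridors of width $\ell$. Lemma~\ref{lem:F} gives
\begin{equation}\label{eq:sand}
\tau^0_{g,n}(\xi)\le\tau^+_{g',n'}(\xi)+C/n'\qquad\text{whenever }g\le g'.
\end{equation}

Next, let $X$ and $Y$ be the sets of sites of $Q_n$ at distance more than $\delta n$, and at most $\ell$, from $Q_n^c$. The measures $\mu^0_{Q_n,g}$ and $\mu^+_{Q_n,g}$ agree once $\sigma_Y$ is given. By Lemma~\ref{lem:screen} with $L=n$, their marginals on $X$ agree up to a factor $e^{o(n^{d-1})}$. So \eqref{eq:gauge} bounds $F^+(A;Q_n)-F^0(A;Q_n)$ by $o(n^{d-1})$ plus $C$ times the number of pairs of $\partial_{Q_n}A$ not contained in $X$. Take $A=\{\xi\cdot x>t\}$ and integrate over the relevant interval of $t$, which has length $O(n)$. We get $0\le\tau^+_{g,n}-\tau^0_{g,n}\le C\delta+o(1)$.

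Together with \eqref{eq:sand}, this shows that the two quantities have a common limit $\tau_*$, and that $\tau_*\le\tau^+_{g',n'}+C/n'$ for all $g'>0$. Letting $g'\downarrow0$ gives $\tau_*-C/n\le\tau^+_{0,n}\le\tau^+_{n^{-1/2},n}$. Hence $\tau^+_{0,n}\to\tau_*$, which is \eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Write $f=\varphi_L(\cdot/L)$ and choose $n$ with $1/g\ll n\ll L$. On a cube $B_i\ni x_i$ of side $n$, Taylor's formula shows that the increments of $f$ differ from those of $x\mapsto L^{-1}\nabla\varphi_L(x_i/L)\cdot x$ by $O(n/L^2)$. By Lemmas~\ref{lem:F}(a) and~\ref{lem:cell},
\[
\widehat F^\#(f;B_i)=n^dL^{-1}\big(\tau(\nabla\varphi(x_i/L))+o(1)\big)
\]
uniformly in $i$. Use a grid of such cubes with corridors of width $\ell$, keeping the cubes near the support of $f$. They lie in $D_L$, and Lemma~\ref{lem:F} gives
\[
\sum_i\widehat F^0(f;B_i)\le\widehat F^0(f;D_L)\le\widehat F^+(f;D_L)\le\sum_i\widehat F^+(f;B_i)+CL^{d-1}/n .
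\]
After division by $L^{d-1}$, both sides are Riemann sums for the integral.
\end{proof}

\section{Bounds on the free energy of a set}\label{sec:sets}
From now on Assumption~\ref{assump} is in force.

\begin{proposition}\label{prop:liminf}
Let $g\to0$ and $gL\to\infty$. If $A_L\subset D_L\subset Q$ and $A_L\to E$, then
\[
\liminf_{L\to\infty}L^{1-d}F^+(A_L;D_L)\ge\Per(E).
\]
Consequently $F^+(A;D)\ge w|A|^\alpha-\oo$ for all regular $A\subset D\subset Q$.
\end{proposition}
\begin{proof}
Let $\chi\in C_c^\infty(\R^d)$ be a probability density. Let $\chi_L(z)=c_LL^{-d}\chi(z/L)$, where $c_L\to1$ is chosen so that $\chi_L$ is a probability on $\Z^d$. Put
\[
f=\sum_z\chi_L(z)\one_{A_L+z}.
\]
Then $f=\varphi_L(\cdot/L)$, where $\varphi_L(y)=c_LL^{-d}\sum_{x\in A_L}\chi(y-x/L)$ converges to $\chi*\one_E$ in $C^2$. For every finite $B$, convexity and translation invariance give
\[
\widehat F^0(f;B)\le\sum_z\chi_L(z)F^0(A_L;B-z)\le F^+(A_L;D_L).
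\]
The last step enlarges $B-z$ to contain $D_L$ and uses Lemma~\ref{lem:F}(b),(c). By Theorem~\ref{thm:smooth}, the lower limit is at least $\int\tau(\nabla(\chi*\one_E))$. Let $\chi$ tend to the Dirac mass and use lower semicontinuity. The second claim follows by compactness and the Wulff inequality.
\end{proof}

Fix $c_0$ with $[-1,1]^d\subset c_0W$. A \emph{droplet} is a set $D\subset\Z^d$ such that $(z+rW)\cap\Z^d\subset D\subset z+(r+c_0)W$ for some $z\in\Z^d$ and $r\ge0$. Droplets contained in $Q$ are regular.

\begin{proposition}\label{prop:limsup}
There is $g_0(L)$ with $Lg_0\to\infty$ such that, if $g\le g_0$, then $F^+(A;D)\le w|A|^\alpha+\oo$ for all droplets $A\subset Q$ and all finite $D\supset A$.
\end{proposition}
\begin{proof}
By monotonicity and a diagonal argument, we may take $D=A$ and $g=\kappa/L$ with $\kappa$ fixed. We may also assume that $z=0$ and $r/L\to s$. If $s=0$, use Lemma~\ref{lem:F}(a).

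Otherwise let $\varphi=\chi*\one_{(s-2\delta)W}$, with $\chi$ supported in $\delta W$. Then $\int\tau(\nabla\varphi)\le\Per(sW)=w|sW|^\alpha$. Apply Theorem~\ref{thm:smooth} with the larger field $L^{-1/2}$. It yields a level set $A'=\{\varphi(\cdot/L)>t\}\subset A$, with $0<t<1$, such that $F^+(A';A)\le w|A|^\alpha+\oo$. Changing the field on $A\setminus A'$ costs at most $2g|A\setminus A'|\le C\kappa\delta L^{d-1}$. Let $\delta\downarrow0$.
\end{proof}

We now link sets to configurations. Given $\eps>0$, we say that $A$ \emph{fits} $\sigma$ in $D$ if, for every box or droplet $U\subset D$,
\[
\big|M_{U\cap A}-m|U\cap A|\big|+\big|M_{U\setminus A}+m|U\setminus A|\big|\le2\eps L^d .
\]

\begin{lemma}\label{lem:fit}
Fix $R$ and $K$. There are $\eps=\eps(L)\to0$, with $\eps^2\ge m(L^{-1/2})-m+L^{-1/4}$, and a family $\cA$ of $e^{\oo}$ regular sets, such that the following hold for large $L$.
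\begin{enumerate}
\item[(a)] Let $D\subset Q$ be a box or a droplet, and let $\eta$ be arbitrary. With $\mu^\eta_{D,h}$-probability at least $1-e^{-KL^{d-1}}$, some $A\in\cA$ fits $\sigma$ in $D$, even with $\eps$ in place of $2\eps$.
\item[(b)] Let $U$ be regular. Under any Ising measure on a superset of $U$ whose field is at most $L^{-1}\log L$ in absolute value,
$|M_U|\le m|U|+\eps L^d$ except with probability $\exp(-L^{d-3/4})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measure $\mu^\eta_{D,h}$ is at most $e^{CL^{d-1}}$ times the marginal of $\mu^-_{Q,0}$ on $D$. The blocks cut by a box or a droplet have total volume $O(L^d/k)$. So (a) follows from Assumption~\ref{assump}, with a larger $K$, on letting $k\to\infty$ and $\eps\to0$ slowly. The family $\cA$ has at most $2^{k^d}$ members.

For (b), put $t=L^{-1/2}$. By \eqref{eq:p}, the mean of $e^{\pm tM_U}$ is at most $\exp(t|U|m(t)+CL^{d-1}\log L)$. Apply Markov's inequality and use $t\eps L^d\ge L^{d-5/8}$.
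\end{proof}

\begin{notation}
Once $R$ and $K$ have been chosen, we fix $g=g(L)$ with
\[
gL\to\infty,\qquad g\le\min\{g_0,L^{-1}\log L\},\qquad g\eps L^d=\oo .
\]
\end{notation}

\section{Proof of the lower bound}\label{sec:low}
Call a measure $\rho$ on $\{-1,1\}^{\Z^d}$ \emph{admissible} if it has two properties:
\begin{itemize}
\item $d\rho=u\,e^{hM_\Lambda}d\mu^-$ for some finite set $\Lambda$ and some decreasing $u\ge0$;
\item $\rho(\psi)\le\mu^-(\psi)$ for all decreasing $\psi\ge0$.
\end{itemize}
This class is translation invariant and contains $\mu^-$. Recall that $E_r=E\cap rW$.

\begin{lemma}\label{lem:local}
Let $\rho=\rho_L$ be admissible.
\begin{enumerate}
\item[(a)] The $\rho$-measure of the event that no $A\in\cA$ fits $\sigma$ in $Q$ is at most $e^{(C_R-K)L^{d-1}}$ for large $L$, where $C_R$ does not depend on $K$.
\item[(b)] Let $A_L\in\cA$ and $A_L\to E$. For almost every $r$ with $rW\subset(-R,R)^d$,
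\[
\limsup_{L\to\infty}L^{1-d}\log\rho(A_L\text{ fits }\sigma\text{ in }Q)\le-\Per(E_r)+2m|E_r|+2\frac d{dr}|E_r|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be finite and $\gamma>0$. Given the spins outside $U$, the measure $e^{-\gamma N_U}\rho$ has a decreasing density with respect to an Ising measure with field at most $h-\gamma$. By FKG it is dominated by $\mu^+_{U,h-\gamma}$. So for every increasing function $\Theta\ge0$ of $\sigma_U$,
\begin{equation}\label{eq:dom}
\rho(e^{-\gamma N_U}\Theta)\le\mu^-(e^{-\gamma N_U})\,\mu^+_{U,h-\gamma}(\Theta).
\end{equation}

(a) Let $\mathcal B$ be the event in question, and take $U=Q$ and $\gamma=K/(\eps L)\le L^{-1/2}$. Let $\Psi=\exp(-\gamma\,\mathrm{dist}(\sigma,\mathcal B))$, for the $\ell^1$ distance on $\{-1,1\}^Q$. Then $\Theta=\Psi e^{\gamma N_Q}$ is increasing, and \eqref{eq:dom} gives
\[
\rho(\mathcal B)\le\rho(\Psi)\le\frac{\mu^-(e^{-\gamma N_Q})}{\mu^+_{Q,h}(e^{-\gamma N_Q})}\,\mu^+_{Q,h}(\Psi).
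\]
By \eqref{eq:p}, the numerator is at most $\exp(\gamma|Q|\eps^2+CL^{d-1})$, where $\gamma|Q|\eps^2=\oo$. The denominator is at least $\exp(-2mh|Q|-CL^{d-1})$. A configuration that is fitted with tolerance $\eps$ lies at distance more than $\eps L^d$ from $\mathcal B$. Hence $\mu^+_{Q,h}(\Psi)\le2e^{-KL^{d-1}}$ by Lemma~\ref{lem:fit}(a).

(b) Take $U=rLW\cap\Z^d$, $A=A_L\cap U$, $\gamma=g+h$ and $\Theta=e^{2gM_A}$. If $A_L$ fits $\sigma$, then $e^{-\gamma N_U}\Theta=e^{-2mh|A|+\oo}$. By Lemma~\ref{lem:fit}(b), $\mu^-(e^{-\gamma N_U})\le e^{\oo}$. By spin flip symmetry,
\[
\mu^+_{U,-g}(\Theta)=\frac{Z^+_U(gs_A)}{Z^+_U(-g)}=\exp\big(F^+(U;U)-F^+(U\setminus A;U)\big).
\]
Insert this in \eqref{eq:dom}, and apply Propositions~\ref{prop:liminf} and~\ref{prop:limsup} and the identity \eqref{eq:slice}.
\end{proof}

Fix a large constant $b$ and let $n=\lfloor bL\rfloor$. The \emph{windows} are the cubes $\Delta=z+[-n,n]^d$ with $z\in n\Z^d$. Put $V_\Delta=N_\Delta/(2mL^d)$.

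\begin{lemma}\label{lem:window}
There is $C$, independent of $b$, such that the following hold for large $L$ and every window $\Delta$.
\begin{enumerate}
\item[(a)] If $\rho$ is admissible and $V_{\Delta'}\le v_c$ holds $\rho$-almost everywhere for all windows $\Delta'$ within distance $L^{3/2}$ of $\Delta$, then
$\rho(V_\Delta\ge v_c-L^{-1})\le e^{-(\Gamma-C/b)L^{d-1}}$.
\item[(b)] $\mu^-(V_\Delta>v_c)\le e^{-\Gamma L^{d-1}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\Delta$ is centered at $0$.

(a) Choose $R$ so that $Q$ contains every window that meets $3c_0bLW$, and choose $K>C_R+\Gamma+1$. By Lemma~\ref{lem:local}(a), and since $|\cA|=e^{\oo}$, it suffices to bound $\rho(A_L\text{ fits})$ for sets $A_L\in\cA$ that fit some configuration satisfying all the stated constraints. Along a subsequence, $A_L\to E$.

Then $|E\cap[-b,b]^d|\ge v_c$, and $E$ has volume at most $v_c$ in each cube of side $b$ that meets $2c_0bW$. In particular $|E_{2c_0b}|\le C$. So there is a set of radii $r\in(c_0b,2c_0b)$ of positive measure with $\frac d{dr}|E_r|\le C/b$. For such $r$, cut $E_r$ into pieces $E^i$ along a grid of side $b$. For a suitable translate of the grid, this adds at most $C|E_r|/b$ to the total perimeter. Therefore
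\[
\Per(E_r)+\frac Cb\ge\sum_iw|E^i|^\alpha\ge wv_c^{-1/d}|E_r|=\Big(2m+\frac\Gamma{v_c}\Big)|E_r|\ge2m|E_r|+\Gamma .
\]
Lemma~\ref{lem:local}(b) completes the proof.

(b) Let $Y_r=N_{rW\cap\Z^d}/2m$. Fix a small $\delta>0$, and define $r_0$ by $\delta r_0^d=0.9v_cL^d$, so that $\Delta\subset r_0W$. By Lemma~\ref{lem:fit}(b), $V_\Delta>v_c$ implies $Y_{r_0}\ge\delta r_0^d$, except with probability $\exp(-L^{d-3/4})$. By the ergodic theorem, $Y_r/r^d\to0$ almost surely. So for some $r=2^jr_0$ with $j\ge0$,
\[
Y_r\ge\delta r^d\quad\text{and}\quad Y_{2r}<2^d\delta r^d .
\]
Apply Lemma~\ref{lem:local} to $\rho=\mu^-$, with $r$ in the role of $L$. The limit sets satisfy $|E_1|\ge\delta$ and $|E_2|\le2^d\delta$. Choosing a radius in $(1,2)$ as before, we find that this event has probability at most
\[
\exp\big(-(w\delta^\alpha-C\delta-o(1))r^{d-1}\big)\le\exp(-0.8w\delta^\alpha r^{d-1}).
\]
Sum over $j$, and note that $0.8w\delta^\alpha r_0^{d-1}\ge0.72\,d\,\Gamma L^{d-1}$ with $0.72\,d>1$.
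\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
First let $\nu=\mu^-$. Let $\Lambda$ be the centered cube of radius $C_1t$, and consider the dynamics $(\sigma(s))$ in which only the spins of $\Lambda$ are updated. By finite speed of propagation, if $C_1$ is large then this process agrees with the original one at time $t$ in the central window, with probability tending to one.

Let $\mathcal R$ be the decreasing event that $V_\Delta\le v_c$ for all windows within distance $L^2$ of $\Lambda$. Let $\rho_s$ be the law at time $s$ of the process killed on leaving $\mathcal R$. The dynamics is reversible for $e^{hM_\Lambda}\mu^-$, so the density of $\rho_s$ with respect to that measure is
\[
u_s(\sigma)=\E_\sigma\big[e^{-hM_\Lambda(\sigma(s))};\ \sigma(s')\in\mathcal R\text{ for all }s'\le s\big].
\]
This function is decreasing by the monotone coupling. Moreover, the unkilled process dominates the stationary zero field process. Hence $\rho_s$ is admissible.

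To leave $\mathcal R$ after time $0$, the process must flip a spin of $\Lambda$ in a window with $V_\Delta\ge v_c-L^{-1}$. By Lemma~\ref{lem:window}, the probability of being killed by time $t$ is at most
\[
Ct^de^{-\Gamma L^{d-1}}+Ct^{d+1}e^{-(\Gamma-C/b)L^{d-1}}.
\]
Since $(d+1)\lambda<\Gamma$, this tends to zero when $b$ is large. On survival, the average spin in the central window is at most $-m+Cb^{-d}$. By translation invariance, and letting $b\to\infty$, we get $\limsup\mu^-P^h_t(\sigma_0)\le-m$. As $\mu^-P^h_t$ dominates $\mu^-$, it converges weakly to $\mu^-$.

If $\nu$ is dominated by $\mu^-$, then $\nu P^h_t$ lies below $\mu^-P^h_t$. It lies above the law at time $t$ of the zero field dynamics started from all minus spins, which also converges to $\mu^-$.
\end{proof}

\section{Proof of the upper bound}\label{sec:up}
Fix $v_0$ with $\Phi(v_0)<0$. Choose $R$ so that $Q$ contains the centered droplets of volume up to $2v_0L^d$, and let $K=2\Gamma+4mv_0+2$. Let $D$ be a droplet of volume $vL^d$ with $v\le2v_0$. All estimates below are translation invariant. For $A\subset D$ define
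\[
\mu_D=\mu^-_{D,h},\qquad \nu_A=\mu^-_{D,gs_A},\qquad I(A)=F^+(A;D)-2mh|A|,\qquad V=\frac{N_D}{2mL^d}.
\]
It is convenient to normalize $\mu_D$ as $\pi=e^{(g+h)m|D|}Z^-_D(h)Z^+_D(g)^{-1}\mu_D$. Then
\[
\log\frac{\pi(\sigma)}{\nu_A(\sigma)}=-I(A)+(g-h)(m|A|-M_A)+(g+h)(m|D\setminus A|+M_{D\setminus A}).
\]
By Lemma~\ref{lem:fit}(b), for regular $A$ we obtain
\begin{align}
\pi&\le e^{-I(A)+\oo}\nu_A&&\text{on the event that $A$ fits $\sigma$ in $D$},\label{eq:up}\\
\nu_A&\le e^{I(A)+\oo}\pi&&\text{outside a set of $\nu_A$-measure }2\exp(-L^{d-3/4}).\label{eq:down}
\end{align}
In particular $e^{-I(A)}\le e^{\oo}\pi(1)$. By Propositions~\ref{prop:liminf} and~\ref{prop:limsup},
\begin{equation}\label{eq:I}
I(A)\ge L^{d-1}\Phi(|A|/L^d)-\oo,\quad\text{with equality up to $\oo$ if $A$ is a droplet or empty}.
\end{equation}
Sum \eqref{eq:up} over the sets $A\cap D$ with $A\in\cA$, and use Lemma~\ref{lem:fit}(a). This first gives $\pi(1)\le e^{2mvL^{d-1}+\oo}$. Then, by the choice of $K$, for every closed interval $\mathcal I$ that meets $[0,v]$,
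\begin{equation}\label{eq:vol}
\pi(V\in\mathcal I)\le\exp\Big(-L^{d-1}\min_{\mathcal I\cap[0,v]}\Phi+\oo\Big).
\end{equation}

Enumerate $\Z^d$ in increasing order of the gauge of $W$, and let $D_j$ be the set of the first $j$ sites. Each $D_j$ with $j\ge1$ is a droplet. Fix $v_1\in(v_c,v_0)$ with $\Phi(v_1)>0$, and put $\kappa=\Gamma-\Phi(v_1)>0$ and $n_1=\lfloor v_1L^d\rfloor$. The first lemma says that a slightly supercritical droplet reaches equilibrium quickly.

\begin{lemma}\label{lem:nucl}
Start from all minus spins. For $j=1,\dots,n_1$ in turn, run the dynamics in $D_j$ with minus boundary condition for time $e^{2\kappa L^{d-1}}$. For large $L$, the final law is within total variation distance $e^{-(\Gamma+1/2)L^{d-1}}$ of $\mu_{D_{n_1}}$.
\end{lemma}
\begin{proof}
Let $D=D_n$ with $n\le n_1$. We claim that for every $u$,
\begin{equation}\label{eq:poinc}
\Var_{\mu_D}u\le e^{\kappa L^{d-1}+\oo}\mu_D(|\nabla u|^2)+5e^{-KL^{d-1}}\|u\|_\infty^2 .
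\end{equation}
We connect each $\nu_A$ to $\nu_\emptyset$ by a chain of overlapping measures, in the spirit of \cite{MR}. Let $A$ be the intersection of $D$ with a member of $\cA$, and let $A_j=A\cap D_j$ for $0\le j\le n$. We have $\Phi(v')-\Phi(v'')\le\kappa$ whenever $v'\le v''\le v_1$. So submodularity and \eqref{eq:I} give
\[
I(A_j)\le I(A)+I(D_j)-I(A\cup D_j)\le I(A)+\kappa L^{d-1}+\oo .
\]
By Lemma~\ref{lem:gap} and \eqref{eq:down},
\[
\Var_{\nu_{A_j}}u\le e^{I(A)+\kappa L^{d-1}+\oo}\pi(|\nabla u|^2)+\exp(-\tfrac12L^{d-3/4})\|u\|_\infty^2 .
\]
The density of $\nu_{A_{j+1}}$ with respect to $\nu_{A_j}$ is bounded, so the two means of $u$ differ by at most $C(\Var_{\nu_{A_j}}u)^{1/2}$. Hence $\nu_A((u-\nu_\emptyset(u))^2)$ obeys the same bound, up to a factor $CL^{2d}$. Multiply by $e^{-I(A)}/\pi(1)\le e^{\oo}$ and sum over $\cA$. Using \eqref{eq:up} and Lemma~\ref{lem:fit}(a), we get \eqref{eq:poinc}.

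The measure $\mu_{D_{n-1}}$ equals $\mu_{D_n}$ conditioned on one spin being $-1$, so it has density at most $C$. Under the dynamics in $D_n$, the density $u_s$ stays bounded by $C$, and $\frac d{ds}\Var\,u_s\le-c\mu_D(|\nabla u_s|^2)$. By \eqref{eq:poinc}, after time $e^{2\kappa L^{d-1}}$ the distance to $\mu_{D_n}$ is at most $Ce^{-KL^{d-1}/2}$. Add up these $n_1$ errors.
\end{proof}

The second lemma moves a supercritical droplet. Let $\cL$ be the generator of the dynamics in a finite cube $\Lambda$ with minus boundary condition. A configuration in $D\subset\Lambda$ is extended by $-1$. For a function $f$, let $\mathrm{med}_D$ be a median of $f$ under $\nu_D=\mu^-_{D,g}$.

\begin{lemma}\label{lem:move}
Let $f:\{-1,1\}^\Lambda\to[0,1]$ be increasing, with $\cL f\le1/T$. Let $D\subset\Lambda$ be a droplet of volume $vL^d$, where $(v_c+v_1)/2\le v\le2v_0$. Let $D'$ be $D$ with one site removed. Then
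\[
|\mathrm{med}_D-\mathrm{med}_{D'}|\le e^{\oo}\theta,\qquad\text{where }\theta=T^{-1}+e^{-(\Gamma-\Phi(v))L^{d-1}} .
\]
\end{lemma}
\begin{proof}
Flips outside $D$ increase $f$, so the generator in $D$ satisfies $\cL_Df\le1/T$. Let $G=\{V\ge v_c\}$, and let $G'\subset G$ be the set of configurations from which one flip leaves $G$. Let $\cL_G$ be $\cL_D$ with those flips suppressed. It is reversible for the restriction of $\pi$ to $G$, and $\cL_Gf\le1/T+|D|\one_{G'}$. Since $\cL_Gf$ has mean zero, \eqref{eq:vol} gives
\[
\pi(\one_G|\cL_Gf|)\le2\pi(G)/T+2|D|\pi(G')\le\theta\,e^{-\Phi(v)L^{d-1}+\oo}.
\]
For $s>0$, let $u$ be $f-\mathrm{med}_D$ truncated to $[-s,s]$. The Dirichlet form $\mathcal E_G$ of $\cL_G$ satisfies
\[
\mathcal E_G(u,u)\le\mathcal E_G(u,f)\le s\,\pi(\one_G|\cL_Gf|).
\]

By \eqref{eq:p}, $\nu_D(e^{-gM_D})\le e^{-gm|D|+CL^{d-1}}$. As $gL\to\infty$ and $v-v_c$ is bounded below, Markov's inequality shows that $\nu_D(G\setminus G')\ge1-e^{-L^{d-1}}$ for large $L$. Now combine Lemma~\ref{lem:gap}, \eqref{eq:down} and \eqref{eq:I}, and use that $0$ is a median of $u$:
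\[
s^2\nu_D(|f-\mathrm{med}_D|\ge s)\le2\Var_{\nu_D}u\le e^{\oo}\big(s\theta+s^2e^{-L^{d-1}}\big).
\]
So for a suitable $s=e^{\oo}\theta$, the probability on the left tends to zero. The measure $\mu^-_{D',g}$ is $\nu_D$ conditioned on an event of probability at least $c$. Hence it gives mass less than $1/2$ to $\{|f-\mathrm{med}_D|\ge s\}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $\lambda_c<\lambda_1<\lambda_2<\min\{\lambda,\Gamma\}$, and put $T_1=e^{\lambda_1L^{d-1}}$ and $T=e^{\lambda_2L^{d-1}}$. Take $v_1$ so close to $v_c$ that $2\kappa<\min\{\lambda_1,(d+1)\lambda_1-\Gamma\}$.

Let $D^*$ be the set of lattice points in the dilate of $W$ of volume $v_0L^d$. Let $\Lambda$ be the centered cube of radius $2T_1$. Fix $\delta\in(0,1)$, and let $\psi$ be the indicator of $\{N_{D^*}\ge2m(1-\delta)|D^*|\}$. For the dynamics in $\Lambda$ with minus boundary condition, define
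\[
f(\sigma)=\int_0^\infty T^{-1}e^{-s/T}\,\E_\sigma\psi(\sigma(s))\,ds .
\]
Then $f$ is increasing, takes values in $[0,1]$, and satisfies $\cL f=(f-\psi)/T\le1/T$.

\emph{The target.} In $D^*$, the function $\Phi$ has its unique minimum over $[0,v]$ at $v$. So \eqref{eq:down}, \eqref{eq:I} and \eqref{eq:vol} give $\pi(1)=e^{-I(D^*)+\oo}$ and $\mu_{D^*}(1-\psi)\le e^{-cL^{d-1}}$. By monotonicity and stationarity, $\mu_{D^*}(1-f)\le\mu_{D^*}(1-\psi)$. Using \eqref{eq:down} again, we get $\mathrm{med}_{D^*}\to1$.

\emph{Growth.} Let $|z|_\infty\le T_1$. We can pass from $z+D_{n_1}$ to $z+D^*$ through $O(L^d)$ droplets, adding one site at a time. By Lemma~\ref{lem:move}, each step changes the median by at most $e^{-cL^{d-1}}$. We can then pass from $z+D^*$ to $D^*$ by unit translations, each performed by first adding and then removing single sites. This takes $O(T_1L^d)$ steps, all through droplets with $\Phi(v)<0$. Each of them changes the median by at most $e^{\oo}/T$. Hence there is $\delta_L\to0$ such that
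\[
\mathrm{med}_{z+D_{n_1}}\ge1-\delta_L\qquad\text{for all }|z|_\infty\le T_1 .
\]

\emph{Nucleation.} For $D=z+D_{n_1}$, we have $\pi(1)\le e^{\oo}$ by \eqref{eq:vol}. So \eqref{eq:down} and \eqref{eq:I} give
\[
\mu_D(f\ge1-\delta_L)\ge e^{-\Phi(v_1)L^{d-1}-\oo}\ge2e^{-\Gamma L^{d-1}} .
\]
Place $c(T_1/L)^d$ disjoint droplets of this form, and cut $[0,T_1]$ into intervals of length $n_1e^{2\kappa L^{d-1}}$. In each droplet and each interval, run the procedure of Lemma~\ref{lem:nucl}, using the clocks and update variables of the true dynamics. These trials are independent, and the true dynamics dominates each of them. Each trial ends in $\{f\ge1-\delta_L\}$ with probability at least $e^{-\Gamma L^{d-1}}$. The number of trials is $\exp(((d+1)\lambda_1-2\kappa)L^{d-1}+\oo)$. Therefore the hitting time $\zeta$ of $\{f\ge1-\delta_L\}$ is at most $T_1$ with probability tending to one.

\emph{Conclusion.} Let $\ominus$ be the all minus configuration. By the strong Markov property,
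\[
f(\ominus)\ge\E_\ominus\big[e^{-\zeta/T}f(\sigma(\zeta))\big]\longrightarrow1 .
\]
The function $s\mapsto\E_\ominus\psi(\sigma(s))$ is nondecreasing. So $\E_\ominus\psi(\sigma(t))\ge f(\ominus)-e^{-t/T}\to1$. The dynamics on $\Z^d$ dominates the one in $\Lambda$. By translation invariance, and since $\delta$ is arbitrary, $\liminf\nu P^h_t(\sigma_x)\ge m$ for every $x$ and every $\nu$.

On the other hand, for fixed $h_0>0$ and $h\le h_0$, the law $\nu P^h_t$ is dominated by the law of the dynamics with field $h_0$ started from all plus spins. That law converges as $t\to\infty$ to the maximal Gibbs state at $h_0$, which tends to $\mu^+$ as $h_0\downarrow0$. So every limit point of $\nu P^h_t$ is dominated by $\mu^+$ and has the same magnetization at each site. It is therefore equal to $\mu^+$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} M. Aizenman and J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.
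\bibitem{BG} L. Boccardo and T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. \textbf{87} (1989), 149--169.
\bibitem{B99} T. Bodineau, \emph{The Wulff construction in three and more dimensions}, Comm. Math. Phys. \textbf{207} (1999), 197--229.
\bibitem{B05} T. Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields \textbf{132} (2005), 83--118.
\bibitem{B06} T. Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields \textbf{135} (2006), 153--168.
\bibitem{BGW} T. Bodineau, B. Graham, and M. Wouts, \emph{Metastability in the dilute Ising model}, Probab. Theory Related Fields \textbf{157} (2013), 955--1009.
\bibitem{BIV} T. Bodineau, D. Ioffe, and Y. Velenik, \emph{Rigorous probabilistic analysis of equilibrium crystal shapes}, J. Math. Phys. \textbf{41} (2000), 1033--1098.
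\bibitem{CM} R. Cerf and F. Manzo, \emph{Nucleation and growth for the Ising model in $d$ dimensions at very low temperatures}, Ann. Probab. \textbf{41} (2013), 3697--3785.
\bibitem{CP} R. Cerf and A. Pisztora, \emph{On the Wulff crystal in the Ising model}, Ann. Probab. \textbf{28} (2000), 947--1017.
\bibitem{CGL} A. Chambolle, A. Giacomini, and L. Lussardi, \emph{Continuous limits of discrete perimeters}, M2AN Math. Model. Numer. Anal. \textbf{44} (2010), 207--230.
\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical mechanics of lattice systems}, Cambridge University Press, 2017.
\bibitem{GMV} A. Gaudilli\`ere, P. Milanesi, and M. E. Vares, \emph{Asymptotic exponential law for the transition time to equilibrium of the metastable kinetic Ising model with vanishing magnetic field}, J. Stat. Phys. \textbf{179} (2020), 263--308.
\bibitem{Gin} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. \textbf{16} (1970), 310--328.
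\bibitem{LP} J. L. Lebowitz and C.-E. Pfister, \emph{Surface tension and phase coexistence}, Phys. Rev. Lett. \textbf{46} (1981), 1031--1033.
\bibitem{Lov} L. Lov\'asz, \emph{Submodular functions and convexity}, Mathematical programming: the state of the art, Springer, 1983, 235--257.
\bibitem{MR} N. Madras and D. Randall, \emph{Markov chain decomposition for convergence rate analysis}, Ann. Appl. Probab. \textbf{12} (2002), 581--606.
\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{Mar} F. Martinelli, \emph{Lectures on Glauber dynamics for discrete spin models}, Lecture Notes in Math., vol. 1717, Springer, 1999, 93--191.
\bibitem{MMR} A. Messager, S. Miracle-Sol\'e, and J. Ruiz, \emph{Convexity properties of the surface tension and equilibrium crystals}, J. Stat. Phys. \textbf{67} (1992), 449--470.
\bibitem{PW} Y. Peres and P. Winkler, \emph{Can extra updates delay mixing?}, Comm. Math. Phys. \textbf{323} (2013), 1007--1016.
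\bibitem{Pis} A. Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Related Fields \textbf{104} (1996), 427--466.
\bibitem{Sar} R. Sarkar, \emph{Small time asymptotics of spectral heat content of isotropic processes}, arXiv preprint, December 2025.
\bibitem{Sch} R. H. Schonmann, \emph{Slow droplet-driven relaxation of stochastic Ising models in the vicinity of the phase coexistence region}, Comm. Math. Phys. \textbf{161} (1994), 1--49.
\bibitem{SS} R. H. Schonmann and S. B. Shlosman, \emph{Wulff droplets and the metastable relaxation of kinetic Ising models}, Comm. Math. Phys. \textbf{194} (1998), 389--462.
\end{thebibliography}
\end{document}
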